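\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mX}{\mathcal{X}}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\CB}{CB}
\DeclareMathOperator{\supp}{supp}

\title{\textbf{Projective Systems of Holes and Maximal Partial Spreads\\ over Arbitrary Finite Fields}}
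\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study partial spreads through the Hamming-metric code defined by the points that they leave uncovered. Over every finite field $\F_q$ and in every dimension, we prove that a partial spread of deficiency at most $(q+1)/2$ can be completed to a spread. This was known for prime $q$, whereas for square $q$ the known range had order $\sqrt q$. For lines of $\PG(3,q)$ and all sufficiently large prime powers $q$ we obtain the exact answer: a maximal partial spread that is not a spread has at most $q^2-q+2$ lines, as Bruen and Thas conjectured in 1976. We also describe the uncovered points when equality holds, and deduce extension theorems for nonlinear rank-metric codes.
\end{abstract}

\section{Introduction}

A partial spread of $\PG(3,q)$ is a set of pairwise skew lines. It has $q^2+1-\delta$ members for some $\delta\ge0$, its \emph{deficiency}, and it is a spread if $\delta=0$. A classical problem asks for the least positive deficiency of a partial spread to which no line can be added. Equivalently, it asks how large a code of $2\times2$ matrices with rank distance $2$ can be without lying in a maximum rank distance (MRD) code.

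Examples with $\delta=q-1$ exist for all $q>3$; see \cite{Bruen,BT,Freeman}. Bruen and Thas \cite{BT} conjectured that they are optimal. Heden \cite{Heden} found a counterexample for $q=7$, which leaves the question for larger fields.

Mesner \cite{Mesner} proved that $\delta\ge\sqrt q+1$, and Bruen \cite{Bruen} related the problem to blocking sets of size $q+\delta$ in $\PG(2,q)$. For odd primes $q$, Blokhuis' theorem \cite{Blokhuis} then gives $\delta\ge(q+3)/2$. In the presence of subfields much less has been proved. Blokhuis and Metsch \cite{BM} excluded $\delta=\sqrt q+1$ for $q>4$. Later work \cite{MS,GS,FS} treats higher dimensions and shows, for small $\delta$ and suitable $q$, that the uncovered points form subgeometries or projections of them. For square $q$ the resulting lower bound still has order $\sqrt q$.

Our point of view resembles that of Alfarano, Borello, Neri and Ravagnani \cite{ABNR}, who study a rank-metric code through an associated projective system and its standard equations. The system that we use consists of the uncovered points, or \emph{holes}; its role as a divisible code is well known \cite{HKK}. The construction of \cite{ABNR} also shows where the difficulty lies. Applied to a scattered linear set over a subfield $\F_r$, it gives a system without lines that satisfies all the standard equations of a set of holes, with $\delta=(q-1)/(r-1)$. Results on planar blocking sets alone, including work on the linearity conjecture \cite{Sziklai}, cannot exclude such systems.

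We exclude them by combining the standard equations with a second property: every form of degree $q-1$ sums to zero over the holes. Our first result is that a maximal partial $t$-spread of $\F_q^n$, with $t\mid n$, that is not a spread satisfies
\begin{equation}\label{eq:A}
\delta>\frac{q+1}{2}
\end{equation}
for all $q$, $n$ and $t\ge2$ (Corollary~\ref{cor:A}). Our second result is that in $\PG(3,q)$, for all sufficiently large prime powers $q$,
\begin{equation}\label{eq:B}
\delta\ge q-1
\end{equation}
(Theorem~\ref{thm:B}). Thus the conjecture of Bruen and Thas has only finitely many exceptions. There is no restriction on the characteristic. We do not compute the threshold for $q$.

The algebraic tools belong to the circle of Cayley--Bacharach theorems, according to which a small set that fails to impose independent conditions on forms lies on a variety of low degree; see \cite{EGH,EP,Couvreur}. Decreasing the weight of a function by subtracting lines is familiar from the study of codes of projective planes \cite{SW}.

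\paragraph{Outline.}
Section~\ref{sec:2} collects the tools. Section~\ref{sec:3} develops the standard equations and proves \eqref{eq:A}. In Section~\ref{sec:4} we approximate the holes by a sum of lines, and in Section~\ref{sec:5} we make the approximation exact and prove \eqref{eq:B}. Two algebraic lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec:2}

\subsection{Partial Spreads and Rank-Metric Codes}

Let $q$ be a power of a prime $p$, let $K$ be the algebraic closure of $\F_q$, and put $[t]=(q^t-1)/(q-1)$. A \textbf{$t$-space} is a subspace of $\F_q^n$ of vector dimension $t$, identified with its $[t]$ projective points. We write $\one_Y$ for the characteristic function of a point set $Y$.

\begin{definition}
Let $t\ge2$ divide $n$. A \textbf{partial $t$-spread} is a set $\mS$ of pairwise disjoint $t$-spaces of $\F_q^n$. Its \textbf{deficiency} is $\delta=[n]/[t]-|\mS|$, and its \textbf{holes} are the $\delta[t]$ points on no member of $\mS$. It is a \textbf{spread} if $\delta=0$, and \textbf{maximal} if no $t$-space consists of holes.
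\end{definition}

Let $\mathcal C\subseteq\F_q^{t\times t}$ be a code, not necessarily linear, of minimum rank distance $t$. The graphs of its matrices, together with $0\times\F_q^t$, form a partial $t$-spread of deficiency $q^t-|\mathcal C|$. This partial spread lies in a spread if and only if $\mathcal C$ lies in an MRD code, that is, a code of size $q^t$ with the same distance.

\subsection{Cayley--Bacharach Sets}

For $Y\subseteq\PP^N(K)$, let $h_Y(i)$ be the codimension of the space of forms of degree $i$ that vanish on $Y$. The zero set of a form $g$ is denoted by $V(g)$.

\begin{definition}
A nonempty finite set $T\subseteq\PP^N(K)$ is $\CB(d)$ if, after representatives are fixed, there are nonzero $a_x\in K$ with $\sum_{x\in T}a_xf(x)=0$ for every form $f$ of degree $d$.
\end{definition}

Let $T$ be $\CB(d)$. If $\deg g\le d$, then $T\setminus V(g)$ is empty or $\CB(d-\deg g)$, with weights $a_xg(x)$. Hence $T$ is $\CB(d')$ for all $d'\le d$, and no form of degree at most $d$ vanishes at all points of $T$ except one. For $2e\le d$, the evaluations of the forms of degree $e$ are self-orthogonal for a nondegenerate diagonal bilinear form on $K^T$. Thus
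\begin{equation}\label{eq:half}
2h_T(e)\le|T|.
\end{equation}

A rational number is \textbf{$p$-integral} if its denominator is prime to $p$. For a function $w$ with such values, $\supp_p(w)$ is the set where $w\not\equiv0\pmod p$. The next two lemmas are classical; for the second see \cite{EGH,Couvreur}.

\begin{lemma}\label{lem:moment}
Let $w$ be a combination, with $p$-integral coefficients, of characteristic functions of subspaces of dimension at least $2$. Then $\supp_p(w)$ is empty or $\CB(q-1)$.
\end{lemma}
\begin{proof}
Choose representatives over $\F_q$, and let $f$ have degree $q-1$. Its sum over the points of a subspace $Y$ is minus its sum over the vectors of $Y$. If $\dim Y\ge2$, every monomial of $f|_Y$ has an exponent smaller than $q-1$, so this sum vanishes. Therefore $\sum_xw(x)f(x)=0$.
\end{proof}

\begin{lemma}\label{lem:collinear}
If $d\ge1$ and $T$ is $\CB(d)$ with $|T|\le2d+1$, then some line contains at least $d+2$ points of $T$.
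\end{lemma}
\begin{proof}
Suppose not, and fix $x\in T$. List the other points so that those on a common line through $x$ are consecutive, and distribute them cyclically into $d$ groups. Each group has at most two points and its span misses $x$. A product of $d$ linear forms then vanishes on $T\setminus\{x\}$ but not at $x$.
\end{proof}

The following two lemmas are proved in the Appendix.

\begin{lemma}\label{lem:sep}
Let the forms $f_1,\dots,f_N$ vanish on a finite set $T\subseteq\PP^N(K)$, and let $x\in T$ be an isolated common zero of them. Then some form of degree $\sum_i(\deg f_i-1)$ vanishes on $T\setminus\{x\}$ but not at $x$.
\end{lemma}

\begin{lemma}\label{lem:base}
Let $T\subseteq\PP^3(K)$ be $\CB(d)$ and lie on a surface of degree $\sigma\le d-2$. Put $e=\lfloor(d-\sigma)/2\rfloor$, and let $Y$ be the common zero set of the forms of degree $e$ vanishing on $T$. Then $2h_Y(e)\le|T|$. If $\dim Y\le1$, then the union $\Gamma$ of the curves in $Y$ contains $T$, and a general plane section $Z$ of $\Gamma$ satisfies
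\[
2\sum_{i=0}^eh_Z(i)\le|T|.
\]
\end{lemma}

\section{The Geometry of Holes}\label{sec:3}

In this section we regard the holes as a projective system. We first derive its standard equations, and then combine them with Lemma~\ref{lem:moment}.

\subsection{The Associated Hamming-Metric Code}

It is convenient to work with a class of sets that is suited to hyperplane sections.

\begin{definition}
Let $t\ge2$. A set $H$ of $\delta[t]$ points is \textbf{$(t,\delta)$-admissible} if $\one_H$ is a combination, with $p$-integral coefficients, of characteristic functions of subspaces of dimension at least $t$.
\end{definition}

The holes of a partial $t$-spread form such a set. Taking the points of $H$ as the columns of a matrix gives a Hamming-metric code, in which the word defined by a hyperplane $\pi$ has weight $|H\setminus\pi|$. We may always enlarge the ambient space so that $n\ge4$.

\begin{lemma}[Standard equations]\label{lem:std}
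Let $H$ be $(t,\delta)$-admissible, with $1\le\delta\le q-1$.
\begin{enumerate}
\item Every hyperplane $\pi$ satisfies $|H\cap\pi|=\delta[t-1]+j(\pi)q^{t-1}$ for an integer $j(\pi)\ge0$.
\item If $t=2$ and $X$ has codimension $c\ge2$, then
\begin{equation}\label{eq:std}
\sum_{\pi\supseteq X}j(\pi)=q^{c-2}|H\cap X|+\delta[c-2].
\end{equation}
\item If $t=2$, a line not contained in $H$ has at most $\delta$ points of $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
By admissibility, $q^{t-1}$ divides $|H\setminus\pi|$. Since $\delta[t-1]<q^{t-1}$, this gives (1). Double counting gives $\sum_{\pi\supseteq X}|H\cap\pi|=[c-1]|H|+q^{c-1}|H\cap X|$, and (2) follows.

For $t=2$ we have $|H|<[3]$. So a subspace of codimension at least $3$ can be enlarged by one dimension without acquiring a point of $H$. Let a line $\ell$ meet $H$ and contain a point $x\notin H$. Choose $X\ni x$ of codimension $3$ and disjoint from $H$. Comparing \eqref{eq:std} for $X+\ell$ and for $X$ gives $|H\cap(X+\ell)|\le\delta$.
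\end{proof}

\begin{example}\label{ex:linear}
Let $q=r^m$ with $m\ge2$, and let $U=\{(x,x^r,y,y^r):x,y\in\F_q\}$. This $\F_r$-space is scattered, so the projective system attached to it in \cite[Section 4]{ABNR} is a set $L_U$ of $\delta(q+1)$ points, where $\delta=(q-1)/(r-1)$. A plane meets $U$ in $\F_r$-dimension $m$ or $m+1$, and hence meets $L_U$ in $\delta$ or $q+\delta$ points. Thus $L_U$ satisfies the conclusions of Lemma~\ref{lem:std}. It contains no line, because $q+1$ is not of the form $(r^k-1)/(r-1)$.
\end{example}

\subsection{An Extension Theorem over Every Field}

\begin{theorem}\label{thm:A}
If $\delta\le(q+1)/2$, then every $(t,\delta)$-admissible set $H$ is a disjoint union of $\delta$ subspaces of dimension $t$.
\end{theorem}
\begin{proof}
Removing a $t$-space from $H$ leaves a $(t,\delta-1)$-admissible set. It therefore suffices to find one $t$-space in $H$ when $\delta\ge1$. We fix $x\in H$ and use induction on $t$.

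Let $t=2$. As in the proof of Lemma~\ref{lem:std}, choose $M$ of codimension $2$ with $M\cap H=\{x\}$. Let $X$ be a hyperplane of $M$ that misses $x$. By \eqref{eq:std}, the values of $j$ on the hyperplanes through $X$ add up to $\delta$. Moreover, exactly one hyperplane $\pi_0$ through $M$ has $j>0$, and $j(\pi_0)=1$. Let $g$ be the product of equations of the other hyperplanes through $X$, with multiplicities $j$. Then $\deg g=\delta-1$, so the set $T=H\setminus V(g)$, which contains $x$, is $\CB(q-\delta)$.

For $y\in T$, equation \eqref{eq:std} shows that $X+y$ lies in $\pi_0$ and has exactly one point of $H$. There are $q+1$ subspaces strictly between $X$ and $\pi_0$, and if $\delta\ge2$, one of them lies in $V(g)$. Hence $|T|\le q+1$, and $|T|\le q$ if $\delta\ge2$. In both cases $|T|\le2(q-\delta)+1$. By Lemma~\ref{lem:collinear}, some line has at least $q-\delta+2>\delta$ points of $H$. It lies in $H$ by Lemma~\ref{lem:std}(3).

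Now let $t\ge3$. Let $W$ be the set of lines through $x$ contained in $H$, viewed as a point set of $\F_q^n/x$. Choose a uniformly random linear functional $\varphi$ vanishing on $x$. The number $|H\cap\ker\varphi|-\delta[t-1]$ is a nonnegative multiple of $q^{t-1}$, with mean $1+(\delta-1)/q<3/2$. Call $\varphi$ \emph{good} if this number is zero. Then
\begin{equation}\label{eq:bad}
\Pr(\varphi\text{ is not good})<\tfrac32q^{1-t}.
\end{equation}
For good $\varphi$, the set $H\cap\ker\varphi$ is by induction a disjoint union of $\delta$ subspaces of dimension $t-1$. A line in this union lies in one of them, since $\delta<q+1$. So $W\cap\ker\varphi$ is a $(t-2)$-space.

We claim that $W$ is a subspace. Take distinct $a,b\in W$. If $t\ge4$, then by \eqref{eq:bad} some good $\varphi$ vanishes on both, so their join lies in $W$. If $t=3$, a good $\varphi$ vanishes on exactly one point of $W$. A random $\varphi$ vanishes on at least two of three given noncollinear points with probability $(3q-2)/q^3\ge2/q^2$. Hence $W$ lies in the line $ab$. If a point of this line were missing from $W$, no $\varphi$ vanishing on it would be good, contrary to \eqref{eq:bad}. This proves the claim.

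Finally, $W$ is nonempty, and by \eqref{eq:bad} some good $\varphi$ does not vanish on all of $W$. Thus $\dim W=t-1$, and $x$ lies on a $t$-space contained in $H$.
\end{proof}

\begin{corollary}\label{cor:A}
Every partial $t$-spread of deficiency at most $(q+1)/2$ lies in a spread. Every code in $\F_q^{t\times t}$ of minimum rank distance $t$ and size at least $q^t-(q+1)/2$ lies in an MRD code.
\end{corollary}

\begin{remark}
Heden's example has $q=7$ and $\delta=5$, so Corollary~\ref{cor:A} is sharp for that field. The corollary also shows that, for $r\ge3$, the complement of the set in Example~\ref{ex:linear} cannot be partitioned into lines.
\end{remark}

\section{From Holes to Lines}\label{sec:4}

We now turn to $\PG(3,q)$. In this section we show that the holes of a maximal partial spread of deficiency less than $q$ are close to a sum of lines.

\begin{notation}\label{not}
We fix a sequence of maximal partial spreads $\mS$ of $\PG(3,q)$ with $q\to\infty$ and $1\le\delta\le q-1$, and we write $H$ for the set of holes. Asymptotic notation refers to this sequence, and we pass to subsequences freely. By Corollary~\ref{cor:A} we have $\delta>q/2$.
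\end{notation}

A plane has $\delta$ holes if it contains a line of $\mS$, and $q+\delta$ holes otherwise. In the second case it is called \textbf{rich}. Lemma~\ref{lem:std} gives the following facts.
\begin{itemize}
\item[(S1)] There are $\delta(q+1)$ rich planes, and a point $x$ lies on $\delta+q\one_H(x)$ of them.
\item[(S2)] A line $\ell$ lies in exactly $|\ell\cap H|$ rich planes, and $|\ell\cap H|\le\delta$.
\end{itemize}
In particular, every line of a rich plane contains a hole. The rich planes are the holes of $\mS$ in the dual space, so every statement below has a dual.

Curves and surfaces are reduced and are taken over $K$; \emph{rational} means defined over $\F_q$. A curve of degree $\gamma$ has $O(\gamma q)$ rational points. By Lang and Weil \cite{LW}, an irreducible variety of dimension $k$ and bounded degree in a fixed projective space has $q^k+O(q^{k-1/2})$ rational points if it is defined over $\F_q$, and $O(q^{k-1})$ otherwise.

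\subsection{Curves and Surfaces}

\begin{lemma}\label{lem:curve}
Let $\Gamma$ be an irreducible curve of degree $\gamma$.
\begin{enumerate}
\item If $\Gamma$ is not a rational line and $q$ is large, then $|\Gamma\cap H|\le\gamma(q+1)/2$.
\item If $\Gamma$ lies in no rational plane, then $R$ rational lines cover at most $\gamma(q+1)R/(R+q)$ of its rational points.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A nonrational line has at most one rational point. If $\Gamma$ lies in no rational plane, then (S1) gives $(q+\delta)|\Gamma\cap H|\le\gamma\delta(q+1)$. A rational plane has fewer than $2q$ holes, which settles $\gamma\ge4$. A conic has at most $q+1$ rational points, and a cubic at most $q+O(\sqrt q)$.

(2) If $z$ points are covered, one of the lines contains $a\ge z/R$ of them. Counting in the planes through this line gives $z\le a+(q+1)(\gamma-a)$.
\end{proof}

\begin{proposition}\label{prop:global}
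Fix $0<\varepsilon\le1/10$. Let $T$ be $\CB(d)$, with $d=q-o(q)$ and $|T|=O(q^2)$. For large $q$ there is a possibly empty surface $\mX$ of degree at most $6|T|/(\varepsilon q)^2$ such that $T\setminus\mX$ lies on a curve of degree at most $|T\setminus\mX|/((1-5\varepsilon)q)$.
\end{proposition}
\begin{proof}
Put $a=\lceil\varepsilon q\rceil$. Nonzero forms of degree $a$ vanishing on $T$ exist. Let $F$ be their greatest common divisor, and put $s=\deg F$ and $\mX=V(F)$. Then
\[
|T|\ge h_T(a)\ge\binom{a+3}3-\binom{a-s+3}3\ge\frac{sa^2}6.
\]
Assume that $T'=T\setminus\mX$ is nonempty. It is $\CB(d-s)$, and two coprime forms of degree at most $a$ vanish on it. By counting coefficients, it also lies on a surface of degree $O(q^{2/3})$. Lemma~\ref{lem:base} thus applies with $e=q/2-o(q)$ and $\dim Y\le1$, and gives a curve $\Gamma\supseteq T'$, say of degree $\gamma$. The two coprime forms stay coprime on a general plane, so Lemma~\ref{lem:sep} gives $h_Z(i)=\gamma$ for $i\ge2a$. Hence $2\gamma(e-2a)\le|T'|$.
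\end{proof}

\begin{proposition}\label{prop:surface}
Let $\mX$ be an irreducible surface of fixed degree $s$. Let $T\subseteq\mX$ be $\CB(d)$, with $d=q-o(q)$ and $|T|\ge\eta q^2$ for a fixed $\eta>0$. Suppose that every curve of degree $\gamma\le sq$ on $\mX$ contains at most $\gamma q/2+o(q^2)$ points of $T$. Then $|T|\ge sq^2/4-o(q^2)$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:base} with $\sigma=s$. If $Y=\mX$, the claim follows from $h_{\mX}(e)=se^2/2+O(q)$. Otherwise $T$ lies on a curve $\Gamma\subseteq\mX$ of degree $\gamma\le se$. By Bertini's theorem, $Z$ consists of $\gamma$ points on an irreducible plane curve $C$ of degree $s$.

For $i>s$, any set of fewer than $h_C(i-s)=si-O(1)$ points of $C$ lies on a curve of degree $i-s$ not containing $C$. By Lemma~\ref{lem:sep}, it imposes independent conditions in degree $i$. Thus $h_Z(i)\ge\min\{\gamma,si\}-O(1)$. Summing over $i\le e$ yields
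\[
\gamma(q-\gamma/s)-o(q^2)\le|T|\le\gamma q/2+o(q^2).
\]
The right inequality gives $\gamma\ge\eta q$. The two together then give $\gamma\ge sq/2-o(q)$. Hence $\gamma=sq/2+o(q)$, and the left inequality is the claim.
\end{proof}

\subsection{Holes on a Surface of Bounded Degree}

For a real function $w$ we write $\|w\|=\sum_x|w(x)|$.

\begin{definition}
A sequence of point sets $T$ is \textbf{lined} if $\|\one_T-\sum_{\ell\in\mL}\one_\ell\|=o(q^2)$ for some sets $\mL$ of rational lines.
\end{definition}

Allowing repetitions in $\mL$ makes no difference, since deleting a repeated line decreases the norm. The next observation lets us treat one surface at a time.

\begin{remark}\label{rem:g}
Let $\mX$ be irreducible of bounded degree, and let $g$ be a nonzero form of least degree vanishing on $H\setminus\mX$. Then $\deg g=O(q^{2/3})$, and by minimality $\mX\not\subseteq V(g)$. So $\mX\cap V(g)$ has $o(q^2)$ rational points. Suppose that $w-\one_H$ is an integer combination of rational lines on $\mX$. Then $\supp_p(w)\setminus V(g)$ lies on $\mX$, and by Lemma~\ref{lem:moment} it is empty or $\CB(d)$, with $d=q-1-\deg g$.
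\end{remark}

\begin{lemma}\label{lem:nonquadric}
If $\mX$ is irreducible of fixed degree $s$ and is not a hyperbolic quadric of $\PG(3,q)$, then $H\cap\mX$ is lined along a subsequence.
\end{lemma}
\begin{proof}
We may assume that $|H\cap\mX|\ge\eta q^2$. Then $\mX$ is defined over $\F_q$, is not a plane, and has $q^2+o(q^2)$ rational points. The lines on $\mX$ form a closed subset of the Klein quadric, of dimension at most $1$, with boundedly many components of bounded degree. Call a one-dimensional component defined over $\F_q$ a \emph{ruling}. Only $O(1)$ rational lines of $\mX$ belong to no ruling.

\emph{Case 1: there is no ruling.} By Lemma~\ref{lem:curve}(1), Proposition~\ref{prop:surface} applies to $H\setminus V(g)$. So $|H\cap\mX|\ge sq^2/4-o(q^2)$, and therefore $s\le4$. By (S1), the average number of rational points of $\mX$ on a rich plane is
\[
\frac{\delta|\mX(\F_q)|+q|H\cap\mX|}{\delta(q+1)}\ge(1+s/4)q-o(q).
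\]
All but $O(q)$ planes contain no rational line of $\mX$, and such a plane has at most $\lfloor s/2\rfloor q+o(q)$ rational points of $\mX$. This forces $s=4$. Hence $\delta=q-o(q)$ and $|H\setminus\mX|=o(q^2)$.

By (S1), some rich plane has $o(q)$ holes outside $\mX$ and contains no rational line of $\mX$. It has $2q-o(q)$ holes on $\mX$, so it meets $\mX$ in two irreducible conics. Each conic has a rational point on $q^2/2+O(q)$ lines, and at least $q^2/4-O(q)$ lines contain a rational point of both. So at least $q^2/4-o(q^2)$ lines of this plane have no hole, contradicting (S2).

\emph{Case 2: there is a ruling $\mF$.} It has $R=q+o(q)$ rational lines. Incidence of lines is a bilinear condition. So for any two rulings, equal or not, either all pairs of lines meet or only $O(q)$ rational pairs do.

If all lines of $\mF$ meet, then $\mX$ is a cone with a rational vertex. The vertex lies on fewer than $2q$ rich planes, each containing at most $s$ lines of $\mX$. Then (S2) gives $|H\cap\mX|=O(q)$, which is false. So the rational lines of $\mF$ have $O(q)$ intersecting pairs, and they cover all but $o(q^2)$ rational points of $\mX$. A second ruling would do the same. All its lines would then meet three pairwise skew rational lines of $\mF$, making $\mX$ a hyperbolic quadric. Thus $\mF$ is the only ruling, and $s\ge3$.

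Let $\mL$ consist of the rational lines of $\mF$ with more than $(q+1)/2$ holes. Put $w=\one_H-\sum_{\ell\in\mL}\one_\ell$ and $T=\supp_p(w)\setminus V(g)$. Apart from $O(q)$ intersection points in total, each line of $\mF$ has at most $(q+1)/2$ points of $T$. In particular, $|T|\le q^2/2+o(q^2)$.

The hypothesis of Proposition~\ref{prop:surface} on curves holds for $T$. Indeed, we may ignore the $o(q^2)$ points on no rational line of $\mF$, and the $O(1)$ rational lines outside $\mF$. Nonrational lines have at most one rational point. Nonlinear plane components have degree at most $s$, and so at most $q+o(q)$ rational points. Lemma~\ref{lem:curve}(2) handles the other components. Since $s/4>1/2$, the proposition forces $|T|=o(q^2)$. As $w\in\{0,\pm1\}$ away from the intersection points, $H\cap\mX$ is lined.
\end{proof}

Hyperbolic quadrics lie on the boundary of this argument and need separate treatment.

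\begin{definition}
A hyperbolic quadric $Q$ is \textbf{balanced} if all but $o(q)$ of its lines have $q/2+o(q)$ holes. It is \textbf{exceptional} if the following hold:
\begin{enumerate}
\item $|H\cap Q|=\tau q^2+o(q^2)$ for a constant $1/2\le\tau<1$, and $Q$ is balanced if $\tau=1/2$;
\item a positive proportion of its tangent planes contain $q+o(q)$ points of $H\cap Q$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:quadric}
Let $Q$ be a hyperbolic quadric. Along a subsequence, $H\cap Q$ is lined or $Q$ is exceptional.
\end{lemma}
\begin{proof}
A balanced quadric is exceptional, so assume that $Q$ is not balanced. Identify $Q$ with $\PP^1\times\PP^1$, and call its lines rows and columns. Let $w$ be obtained from $\one_H$ by subtracting the rows with more than $(q+1)/2$ holes. After possibly exchanging rows and columns, $T=\supp_p(w)\setminus V(g)$ has at most $(1/2-\eta)q^2$ points, for a fixed $\eta>0$. Here $g$ and $d$ are as in Remark~\ref{rem:g}. Forms of degree $d$ restrict onto the forms of bidegree $(d,d)$. By \eqref{eq:half}, $T$ lies on a curve of bidegree at most $(k,k)$, with $k\le(1-\eta)q/2$.

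Keep a minimal set of components of this curve that covers $T$. Suppose that one of them, $C$, has bidegree $(i,j)$ with $i,j\ge1$. Multiplying by the equations of the others, we find a nonempty $T_C\subseteq T\cap C$ that imposes dependent conditions in bidegree $(d-k+i,d-k+j)$. These forms cut out on $C$ a complete linear system of degree $(d-k)(i+j)+2ij$. Moreover,
\[
2p_a(C)-2<2ij,\qquad |T_C|\le\min\{i,j\}(q+1)\le(d-k)(i+j).
\]
By Riemann--Roch the conditions are independent, a contradiction. So $T$ is covered by a set $A$ of rows and a set $B$ of columns, with $|A|,|B|\le k$.

Fix a row $\ell\in A$. Let $c$ be the most frequent of the at most three values of $w$ on its points outside the columns of $B$. Apply Remark~\ref{rem:g} to $w-c\one_\ell$, and multiply by the equations of the other lines of $A\cup B$. What remains is empty, or is a $\CB(d-|B|)$ subset of $\ell$ with at most $\frac23(q+1-|B|)$ points. The latter is impossible, as such a set has more than $d-|B|$ points. So $w\equiv c\pmod p$ on $\ell$ outside $V(g)$ and the columns of $B$. The same argument applies to each column of $B$.

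Subtracting all these multiples of lines leaves a function whose support modulo $p$, outside $V(g)$, lies in $A\times B$. A point of this grid can be separated from the others in bidegree $(k,k)$, so that support is empty. We have shown that
\[
\one_H(u,v)\equiv\alpha(u)+\beta(v)\pmod p\qquad\text{on }Q\setminus V(g),
\]
where $\alpha$ and $\beta$ take boundedly many values. If one of them is constant modulo $p$ outside $o(q)$ arguments, then $H\cap Q$ is lined. Otherwise each takes two residues with positive density. For odd $p$ their sums give at least three residues, which is impossible.

So $p=2$. Let $a,b\in(0,1)$ be the limiting densities of the sets where $\alpha$ and $\beta$ are odd. A typical point where both are odd is not a hole, and its two lines carry $(2-a-b)q+o(q)$ holes. A typical point where both are even is not a hole either, and its lines carry $(a+b)q+o(q)$ holes. By (S1) and (S2), the two lines through a non-hole carry at most $\delta+1$ holes. Hence $a+b=1$, and $Q$ is exceptional with $\tau=a^2+b^2$.
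\end{proof}

\subsection{Approximation by Lines}

\begin{proposition}\label{prop:lined}
Along a subsequence, $H$ is lined.
\end{proposition}
\begin{proof}
Since $|H|<q^2$, there are at most two exceptional quadrics. Pass to a subsequence with as many as possible, and let $H_0$ be the set of holes outside them. It is empty or $\CB(q-5)$.

We first show that $H_0$ is lined. If not, its distance from every sum of lines is at least $\eta q^2$ along a subsequence. Apply Proposition~\ref{prop:global} to $H_0$ with $\varepsilon<\eta/12$. It gives a surface $\mX$ of bounded degree, and a curve of degree $\gamma$ through $T=H_0\setminus\mX$. Let $\mL$ be the set of rational lines in this curve, and let $z$ be the number of points of $T$ on none of them. By Lemma~\ref{lem:curve}(1) we have $2z\le(\gamma-|\mL|)(q+1)$. Hence
\[
\Big\|\one_T-\sum_{\ell\in\mL}\one_\ell\Big\|=|\mL|(q+1)-|T|+2z\le\gamma(q+1)-|T|\le11\varepsilon q^2.
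\]
By Lemmas~\ref{lem:nonquadric} and~\ref{lem:quadric} and the choice of the subsequence, we may assume that $H_0$ meets each component of $\mX$ in a lined set. Distinct components share $O(q)$ rational points. So $H_0$ is within $11\varepsilon q^2+o(q^2)$ of a sum of lines, a contradiction. It remains to exclude exceptional quadrics.

\emph{One exceptional quadric $Q$.} The set $H_0$ is approximated by $\delta-\tau q+o(q)$ lines, which we may take outside $Q$. Each lies in at most two tangent planes of $Q$, and each point lies on $O(q)$ tangent planes. So all but $o(q^2)$ tangent planes contain $\delta-\tau q+o(q)$ points of $H_0$. Some plane then has $\delta+(1-\tau)q+o(q)$ holes, which is neither $\delta$ nor $q+\delta$.

\emph{Two exceptional quadrics $Q_1,Q_2$.} Both have $\tau=1/2$, so both are balanced, and $|H_0|=o(q^2)$. By (S2), $Q_1$ has $q^2/2+o(q^2)$ rich tangent planes. A typical one, $\pi$, contains $o(q)$ points of $H_0$, meets $Q_2$ in an irreducible conic $C$, and meets $Q_1$ in two lines with $q/2+o(q)$ holes each.

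Write the points of these two lines, other than their intersection, as $(0,1,x)$ and $(1,0,y)$. Let $A,B\subseteq\F_q$ be the parameters of their non-holes. Projection from $(1,-a,b)$, with $a\ne0$, is the map $x\mapsto y=ax+b$, and we identify the point with this map. Every line of $\pi$ has a hole, so all but $o(q^2)$ of the lines joining $A$ to $B$ contain two rational points of $C$. Therefore
\[
\sum_{z\in C}|z(A)\cap B|\ge2|A||B|-o(q^2)=q^2/2-o(q^2).
\]
Thus $C$ has a subset $C'$ of $q-o(q)$ maps that send $A$ to $B$ up to $o(q)$ points. All maps $z_1z_0^{-1}z$ with $z_0,z_1,z\in C'$ have this property too.

For random $(a,b)\in\F_q^2$ the values $ax+b$ are pairwise independent. So the number of $x\in A$ with $ax+b\in B$ has mean $q/4+o(q)$ and variance $q/8+o(q)$. By Chebyshev's inequality, at most $2q+o(q)$ maps have the property above. Left composition with an invertible affine map is a projectivity of $\pi$, and distinct irreducible conics share at most four points. For fixed $z_0$, at most two of the conics $z_1z_0^{-1}C$ are therefore distinct.

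It follows that the stabilizer of $C$ in the affine group has order at least $q/2-o(q)$. Its quotient by its translation subgroup is cyclic. So it has a subgroup of order at least $3$ that consists of translations or has a common fixed point. The orbit of a point of $C'$ under this subgroup consists of at least three collinear points of $C$, a contradiction.
\end{proof}

\section{Maximal Partial Spreads: Size and Structure}\label{sec:5}

We keep Notation~\ref{not}. We first remove the error term from Proposition~\ref{prop:lined}, and then read off the deficiency.

\subsection{An Exact Decomposition}

\begin{proposition}\label{prop:exact}
Along a subsequence, $\one_H=\sum_\ell c_\ell\one_\ell$ with integers $c_\ell$ such that the negative coefficients add up to $o(q)$ in absolute value, and each plane contains $O(1)$ lines with $c_\ell\ne0$.
\end{proposition}
\begin{proof}
Take $\mL$ such that $w_0=\one_H-\sum_{\ell\in\mL}\one_\ell$ has norm $o(q^2)$. After discarding $o(q)$ lines, each line of $\mL$ has $q-o(q)$ holes. By (S2), both $\delta$ and $|\mL|$ are $q+o(q)$. At most two lines of $\mL$ lie in a plane, and dually at most two pass through a point. Hence $-2\le w_0\le1$.

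For any integer vector $c$ indexed by the lines, define
\[
w=\one_H-\sum_\ell c_\ell\one_\ell,\qquad w^*(\pi)=j(\pi)-\sum_{\ell\subseteq\pi}c_\ell,\qquad\kappa=\delta-\sum_\ell c_\ell,
\]
where $j(\pi)$ is $1$ if $\pi$ is rich and $0$ otherwise. For every point $x$, plane $\pi$ and line $m$, the standard equations give
\begin{equation}\label{eq:dual}
\sum_{\pi'\ni x}w^*(\pi')=\kappa+qw(x),\quad
\sum_{y\in\pi}w(y)=\kappa+qw^*(\pi),\quad
\sum_{y\in m}w(y)=\sum_{\pi'\supseteq m}w^*(\pi').
\end{equation}
Both $w$ and $w^*$ have total sum $\kappa(q+1)$. Summing $w(x)w^*(\pi)$ over incident pairs in two ways thus gives $\sum w^2=\sum(w^*)^2$. In particular, $\|w_0^*\|\le2\|w_0\|=o(q^2)$.

Now choose $c$ to minimize
\[
\|w\|+\|w^*\|+q\sum_\ell|c_\ell-\one_{\mL}(\ell)|.
\]
The minimum is $o(q^2)$. So $\kappa=o(q)$, and the set $\mM$ of lines with $c_\ell\ne\one_{\mL}(\ell)$ has size $o(q)$. This choice is self-dual.

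\emph{Step 1: $w$ is small on lines and on curves in no rational plane.} Let $\Gamma$ be a rational line, or an irreducible curve in no rational plane, and let $\gamma$ be its degree. Put $\mu=(\sum_{\pi\supseteq\Gamma}w^*(\pi)-\kappa)/q$. A plane not containing $\Gamma$ meets it in at most $\gamma$ points, so \eqref{eq:dual} gives
\begin{equation}\label{eq:dev}
\sum_{x\in\Gamma(\F_q)}|w(x)-\mu|\le\gamma\|w^*\|/q.
\end{equation}
If $\Gamma$ lies in no rational plane, then $\mu=o(1)$, and $w$ is nonzero at only $o(\gamma q)$ of its points.

For a rational line $m$, the dual inequality holds with the same $\mu$. So $\mu$ is within $o(1)$ of an integer $\nu$, and $w$ and $w^*$ equal $\nu$ at all but $o(q)$ of the points and planes incident with $m$. If $\nu\ne0$, adding its sign to $c_m$ lowers $\|w\|+\|w^*\|$ by $2q-o(q)$, contradicting minimality. Hence $\nu=0$, and \eqref{eq:dev} gives, uniformly in $m$,
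\begin{equation}\label{eq:line}
\sum_{x\in m}|w(x)|\le(1+o(1))\|w^*\|/q=o(q).
\end{equation}

\emph{Step 2: planes.} In any plane, $w_0$ is nonzero at no more than $5q+o(q)$ points, since these are holes or lie on lines of $\mL$. On a line of $\mM$, all but $o(q)$ points have $w=0$ and $w\ne w_0$. So a plane contains at most five lines of $\mM$. Consequently it contains $O(1)$ lines with $c_\ell\ne0$, and $O(q)$ points with $w\ne0$.

\emph{Step 3: $w\equiv0\pmod p$.} Otherwise $T=\supp_p(w)$ is $\CB(q-1)$ and has size $o(q^2)$. In Proposition~\ref{prop:global} with $\varepsilon=1/20$, the surface is then empty. So some irreducible curve of degree $\gamma$ contains at least $3\gamma q/4$ points of $T$. By Step 1, it lies in a rational plane and $\gamma\ge2$. By Step 2, $\gamma$ is bounded. The curve then has at most $q+O(\sqrt q)$ rational points, a contradiction.

\emph{Step 4: $w=0$.} By \eqref{eq:line}, the points on lines of $\mM$ contribute $o(1)\|w^*\|$ to $\|w\|$. At any other point with $w\ne0$ we have $w=w_0$. By Step 3 this value is $-2$, so the point lies on two lines of $\mL$. Summing \eqref{eq:line} over $\mL$ gives
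\[
2\|w\|\le(1+o(1))\|w^*\|.
\]
Dually, $2\|w^*\|\le(1+o(1))\|w\|$. Hence $w=0$.
\end{proof}

\subsection{The Bruen--Thas Bound}

\begin{theorem}\label{thm:B}
There is a constant $q_0$ such that, for every prime power $q\ge q_0$, a maximal partial spread of $\PG(3,q)$ that is not a spread has at most $q^2-q+2$ lines. If equality holds, there are two skew lines $a,b$ and pairwise skew lines $\ell_0,\dots,\ell_q$ meeting both, such that the set of holes is $(\ell_0\cup\dots\cup\ell_q)\setminus(a\cup b)$.
\end{theorem}
\begin{proof}
Otherwise there is a sequence of counterexamples as in Notation~\ref{not}, and we may take $c$ as in Proposition~\ref{prop:exact}. Call a line positive or negative according to the sign of its coefficient. Let $P$ and $-N$ be the sums of the positive and of the negative coefficients. Then $P-N=\delta$ and $N=o(q)$. Also $N>0$, because $H$ contains no line.

Let a line have coefficient $-\nu<0$. Since $\one_H\ge0$ at each of its points, $P\ge\nu(q+1)$. Thus $\nu=1$ and $N\ge2$. Moreover, $q+1$ positive lines meet it in distinct points, and only $o(q)$ positive lines miss it. If two negative lines met, their plane would contain $q-o(q)$ positive lines. So the negative lines are pairwise skew.

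If $N=2$, then $P=q+1$ and $\delta=q-1$. The positive lines meet each of the two negative lines in distinct points, so they are pairwise skew and $H$ has the stated form.

Let $N\ge3$. The transversals of three negative lines form a regulus $\mR$ on a quadric $Q$, and $q-o(q)$ of them are positive. Every negative line meets at least three of these, so it belongs to the opposite regulus $\mR'$. Let $k$ be the number of lines of $\mR$ with coefficient $0$, and let $P_0$ be the number of positive lines not on $Q$. Each of the $kN$ points where these $k$ lines meet a negative line lies on a positive line not on $Q$. Hence $P_0\ge kN/2$, and $P_0\ge N$ if $k\ge1$. We also have
\[
\delta\ge q+1-k+P_0-N.
\]
For $k=1$ this gives $\delta\ge q$. For $k\ge3$ it gives $\delta\ge q-1+(k-2)(N-2)/2>q-1$. So $k\in\{0,2\}$.

Subtract $1$ from the coefficients on $\mR$ and add $1$ to those on $\mR'$. This gives another expression for $\one_H$, with exactly $k$ negative lines, which are pairwise skew and have coefficient $-1$. If $k=0$, then $H$ contains a line, which is impossible. If $k=2$, the argument for $N=2$ applies. So the members of the subsequence are not counterexamples, a contradiction.
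\end{proof}

Together with the constructions of \cite{Bruen,BT,Freeman}, this determines the extremal values.

\begin{corollary}
For all sufficiently large prime powers $q$, the largest maximal partial spreads of $\PG(3,q)$ other than spreads have exactly $q^2-q+2$ lines. The largest codes in $\F_q^{2\times2}$ of minimum rank distance $2$ that lie in no MRD code have exactly $q^2-q+1$ codewords.
\end{corollary}

\section*{Appendix}

The first proof uses the classical Bezoutian; see \cite{SS}. We need Wiebe's theorem \cite[Section 2.3]{BH} in the following form. Let $y_1,\dots,y_N$ be a regular system of parameters of a regular local ring, and let the elements $f_i=\sum_ja_{ij}y_j$, for $1\le i\le N$, form a regular sequence. Then $\det(a_{ij})\notin(f_1,\dots,f_N)$.

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
Work in an affine chart containing $T$. Write
\[
f_i(Y)-f_i(X)=\sum_ja_{ij}(X,Y)(Y_j-X_j),\qquad\deg a_{ij}\le\deg f_i-1,
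\]
and put $\Delta=\det(a_{ij})$. Let $A$ be the localization of $K[Y]/(f_1,\dots,f_N)$ at $x$. Since $x$ is isolated, the $f_i$ form a regular sequence there, so $\Delta(x,Y)\ne0$ in $A$.

If $z\ne x$ is another common zero, Cramer's rule gives $(Y_j-z_j)\Delta(z,Y)=0$ in $A$ for every $j$. Some $Y_j-z_j$ is a unit of $A$, so $\Delta(z,Y)=0$ in $A$. Choose a $K$-linear map $\lambda:A\to K$ with $\lambda(\Delta(x,Y))\ne0$. Applying $\lambda$ to the coefficients of $\Delta(X,Y)$, viewed as a polynomial in $X$, and homogenizing gives the required form.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
The same forms of degree $e$ vanish on $T$ and on $Y$, so \eqref{eq:half} gives the first claim. Let $\dim Y\le1$, and let $f_1$ define the given surface. Suppose that $x\in T$ is isolated in $Y$. Choose $f_2$ of degree $e$ vanishing on $T$ but on no component of $V(f_1)$. Then choose $f_3$ of degree $e$ vanishing on $T$ but on no component of $V(f_1)\cap V(f_2)$ through $x$. By Lemma~\ref{lem:sep}, a form of degree $\sigma+2e-3\le d$ separates $x$ from the rest of $T$, which is impossible. Hence $T\subseteq\Gamma$.

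A general linear form is not a zero divisor in the homogeneous coordinate ring of $\Gamma$. Therefore $h_\Gamma(i)-h_\Gamma(i-1)\ge h_Z(i)$ for all $i\ge0$. Summing over $i\le e$ and using $h_\Gamma(e)\le h_Y(e)$ completes the proof.
\end{proof}

\end{document}
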